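\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\cl}{cl}

\title[Fractional intersections of $k$ matroids]{A common generalization of theorems of Edmonds and F\"uredi for intersections of $k$ matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose that $k\geq 2$ and that a vector $x$ lies in the independent set polytope of each of $k$ matroids. We prove that $x/(k-1)$ is a convex combination of common independent sets. Equivalently, the standard linear relaxation of weighted $k$-matroid intersection has integrality gap at most $k-1$. This settles a conjecture of Lee, Sviridenko, and Vondr\'ak, also posed by Aharoni, Berger, Guo, and Kotlar, which was known for $k\leq 3$. The bound is attained whenever $k-1$ is a prime power.
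\end{abstract}

\maketitle

\section{Introduction}

For a family $\C$ of subsets of a finite set $V$, write $P(\C)\subseteq\R^V$ for the convex hull of the characteristic vectors of its members. We identify a matroid with its family of independent sets (the terminology is reviewed in Section \ref{preliminaries}). A \textit{fractional common independent set} of matroids $\M_1,\dots,\M_k$ on $V$ is a point of $P(\M_1)\cap\dots\cap P(\M_k)$. Given weights $w\in\R^V_{\geq 0}$, put
\[
\nu_w=\max\Big\{w(I)\ \Big|\ I\in\bigcap_{i=1}^k\M_i\Big\},\qquad
\nu^*_w=\max\Big\{w\cdot x\ \Big|\ x\in\bigcap_{i=1}^kP(\M_i)\Big\},
\]
where $w(I)=\sum_{e\in I}w(e)$. Clearly $\nu_w\leq\nu_w^*$. Our subject is a conjectured bound in the other direction. It was made by Lee, Sviridenko, and Vondr\'ak, and was raised again by Aharoni, Berger, Guo, and Kotlar \cite{ABGK}.

\begin{conjecture}[Lee-Sviridenko-Vondr\'ak \cite{LSV}]\label{conj}
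Any $k\geq 2$ matroids on $V$ and any $w\in\R^V_{\geq0}$ satisfy $\nu_w^*\leq(k-1)\nu_w$.
\end{conjecture}

No smaller factor is possible when $q=k-1$ is a prime power. Take $V$ to be the $q^2$ points of an affine plane of order $q$, whose lines fall into $k$ parallel classes. Call a set independent in $\M_i$ if it has at most one point on each line of the $i$th class, and give every point weight $1$. Any two points are collinear, so $\nu_w=1$. The constant vector $1/q$ lies in every $P(\M_i)$, so $\nu_w^*\geq q$.

For $k=2$, the conjecture is the polyhedral form of the matroid intersection theorem.

\begin{theorem}[Edmonds \cite{Edmonds}]\label{thm:edmonds}
Any two matroids on $V$ satisfy $P(\M_1)\cap P(\M_2)=P(\M_1\cap\M_2)$.
\end{theorem}

For larger $k$, the main evidence comes from hypergraphs. The next theorem was proved by F\"uredi for unit weights. For general weights see Chan and Lau, and also the earlier work of F\"uredi, Kahn, and Seymour \cite{FKS}.

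\begin{theorem}[F\"uredi \cite{Furedi}, Chan-Lau \cite{ChanLau}]\label{thm:furedi}
In a $k$-partite $k$-uniform hypergraph with $k\geq2$ and nonnegative edge weights, the weight of any fractional matching is at most $k-1$ times the largest weight of a matching.
\end{theorem}

This is the case of Conjecture \ref{conj} in which $V$ is the edge set of the hypergraph and $\M_i$ consists of the sets of edges that are pairwise disjoint in the $i$th side. The common independent sets are then the matchings, and the fractional common independent sets are the fractional matchings.

For arbitrary matroids, one further value of $k$ has been settled.

\begin{theorem}[Linhares-Olver-Swamy-Zenklusen \cite{LOSZ}]\label{thm:three}
Any three matroids on $V$ and any $w\in\R^V_{\geq0}$ satisfy $\nu_w^*\leq2\nu_w$.
\end{theorem}

For $k\geq4$, the greedy algorithm gives $\nu^*_w\leq k\nu_w$ (see \cite{ABGK,LOSZ}). We also recall a 2026 announcement by Cong and Zhao of the factor $k-1+1/k$. We quote it from memory and do not use it.

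There has been recent progress on the related covering problem. Let $\chi(\C)$ be the least number of members of $\C$ whose union is $V$.

\begin{theorem}[Aharoni-Berger-Jo\'o-Kotlar-Ziv \cite{ABJKZ}]\label{thm:cover}
Loopless matroids $\M_1,\dots,\M_k$ on $V$ satisfy $\chi\big(\bigcap_i\M_i\big)-1\leq\sum_i\big(\chi(\M_i)-1\big)$.
\end{theorem}

To compare this with Conjecture \ref{conj}, suppose that $x$ attains $\nu_w^*$ and that $d$ is a common denominator of its coordinates. After each $e$ is replaced by $dx(e)$ parallel copies, every matroid is covered by $d$ independent sets. Theorem \ref{thm:cover} then gives the factor $k-(k-1)/d$, which tends to $k$ as $d$ grows.

Our main result proves Conjecture \ref{conj} for every $k$, in a stronger form that allows the polytopes to be scaled differently.

\begin{theorem}[Main theorem]\label{thm:main}
Let $k\geq 2$, let $\M_1,\dots,\M_k$ be matroids on $V$, and let $0<t_1\leq\dots\leq t_k$. If $x\in t_iP(\M_i)$ for every $i$, then for every $w\in\R^V_{\geq0}$ there is a set $I\in\bigcap_i\M_i$ with
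\[
w\cdot x\leq(t_2+\dots+t_k)\,w(I).
\]
\end{theorem}

Taking all $t_i=1$ gives Conjecture \ref{conj}, and with it Theorems \ref{thm:edmonds}, \ref{thm:furedi}, and \ref{thm:three}. The polytope $P(\bigcap_i\M_i)$ is closed downwards in $\R^V_{\geq0}$, so by separation the conclusion says that $x\in(t_2+\dots+t_k)P(\bigcap_i\M_i)$. For loopless matroids and the all-ones vector $x$, this is a companion to Theorem \ref{thm:cover} for the fractional covering number $\chi^*$:
\[
\chi^*\Big(\bigcap_{i=1}^k\M_i\Big)\leq\sum_{i=1}^k\chi^*(\M_i)-\min_i\chi^*(\M_i).
\]

The conjecture in \cite{LSV} has a second part, on matchoids, which follows from the same lemmas. We believe that it was included in the announcement mentioned above, and we claim no priority for it.

\begin{theorem}\label{thm:matchoid}
Let $\M_1,\dots,\M_n$ be matroids on sets $V_1,\dots,V_n$ with union $V$, where each element lies in at most $k$ of the $V_i$. If $x|_{V_i}\in P(\M_i)$ for every $i$, then for every $w\in\R_{\geq0}^V$ there is a set $I$ such that $I\cap V_i\in\M_i$ for every $i$ and $w\cdot x\leq(k-1+1/k)\,w(I)$.
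\end{theorem}

The proof has some resemblance to the work of Berger and McGinnis \cite{BM} on rainbow sets in two matroids. They measure each loss by rank in a contraction, and they leave the global choice to a topological theorem \cite{AB}. Their decisive step saves one unit of rank: a chosen element is released from the circuits of the matroid, and is handled through the pairs it forms within its class of a partition. We make a similar saving for every element, in a matroid that depends on the element, and this is what turns $k$ into $k-1$. The accounting in \cite{BM} is by homological connectivity, which does not see weights. Ours is by prices, and our topological tool is Brouwer's theorem.

Several ingredients are borrowed. Splitting a matroid along its tight sets is the refinement step of \cite{LOSZ}, and our ordering of the elements is that of \cite{ChanLau}. The prices are built from the principal partition of a matroid \cite{Fujishige}, whose minors were used for greedy selection by Soto \cite{Soto}. Paying for blocked elements with the prices of accepted ones is familiar from prophet inequalities \cite{KW}, where prices have also been found as fixed points \cite{CCFPW}.

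\section{Preliminaries}\label{preliminaries}

We first fix notation, and then describe two ways of splitting a matroid into minors. A \textit{matroid} $\M$ on a finite set $E$ is a nonempty family of subsets of $E$, called \textit{independent}, that is closed under taking subsets and has the following property: for every $S\subseteq E$, all maximal independent subsets of $S$ have the same size. This size is the \textit{rank} $\rho_\M(S)$. The rank function is submodular, that is,
\[
\rho_\M(S\cup T)+\rho_\M(S\cap T)\leq\rho_\M(S)+\rho_\M(T).
\]
The \textit{closure} $\cl_\M(S)$ consists of the elements $e$ with $\rho_\M(S\cup\{e\})=\rho_\M(S)$, and $S$ is a \textit{flat} if $\cl_\M(S)=S$. The matroid is \textit{loopless} if $\emptyset$ is a flat. A general reference is \cite{Oxley}.

For $S\subseteq T\subseteq E$, the minor $(\M|T)/S$ is the matroid on $T\setminus S$ in which a set $A$ has rank $\rho_\M(A\cup S)-\rho_\M(S)$. A set is independent in a \textit{direct sum} of matroids on disjoint ground sets if its part in each summand is independent. Submodularity and induction on $m$ show that every chain $\emptyset=T_0\subseteq T_1\subseteq\dots\subseteq T_m=E$ satisfies
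\begin{equation}\label{eq:chain}
\bigoplus_{a=1}^m\,(\M|T_a)/T_{a-1}\ \subseteq\ \M.
\end{equation}

We use two classical theorems.

\begin{theorem}[Edmonds \cite{Edmonds}]\label{thm:polytope}
For a matroid $\M$ on $E$,
\[
P(\M)=\{x\in\R^E_{\geq0}\mid x(S)\leq\rho_\M(S)\text{ for all }S\subseteq E\}.
\]
\end{theorem}

\begin{theorem}[Brouwer]\label{thm:brouwer}
Every continuous map from a nonempty compact convex subset of $\R^V$ to itself has a fixed point.
\end{theorem}

The first splitting is the principal partition \cite{Fujishige,Soto}. We give a proof because we need continuity also at vectors with zero coordinates.

\begin{lemma}\label{lem:density}
Let $\N$ be a loopless matroid on $E$. To every $\lambda\in\R^E_{\geq0}$ one can assign a vector $\theta_\lambda\in\R^E_{\geq0}$ and a loopless matroid $\N_\lambda\subse\N$ on $E$ so that:
\begin{enumerate}
\item[(a)] the map $\lambda\mapsto\theta_\lambda$ is continuous, and $\theta_\lambda\geq\lambda$;
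\item[(b)] $\theta_\lambda\cdot x\leq\lambda(E)$ for every $x\in P(\N)$;
\item[(c)] $\lambda(\cl_{\N_\lambda}(I))\leq\theta_\lambda(I)$ for every $I\in\N_\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\rho=\rho_\N$. For $s\geq0$, the function $g_s(S)=\lambda(S)-s\rho(S)$ is supermodular, so a union of two maximizers is a maximizer. Let $F_s(\lambda)$ be the largest maximizer. Since $\lambda\geq0$, it is a flat, and $F_0(\lambda)=E$. Since $\N$ is loopless, $F_s(\lambda)=\emptyset$ for $s>\lambda(E)$.

We claim that for $\lambda,\mu\in\R_{\geq0}^E$ and $s\geq s'\geq0$,
\begin{equation}\label{eq:nested}
\|\lambda-\mu\|_1\leq s-s'\quad\Longrightarrow\quad F_s(\lambda)\subseteq F_{s'}(\mu).
\end{equation}
Put $A=F_s(\lambda)$ and $B=F_{s'}(\mu)$, and suppose that $A\not\subseteq B$. As $B$ is a flat, $d=\rho(A\cup B)-\rho(B)$ is at least $1$. The inequality $g_s(A)\geq g_s(A\cap B)$ and submodularity give
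\[
\lambda(A\setminus B)\geq s\big(\rho(A)-\rho(A\cap B)\big)\geq sd.
\]
Hence $\mu(A\setminus B)\geq sd-(s-s')\geq s'd$. So $A\cup B$ also maximizes $\mu-s'\rho$, contrary to the choice of $B$. This proves \eqref{eq:nested}.

Taking $\mu=\lambda$ shows that $F_s(\lambda)$ shrinks as $s$ grows. Moreover, $e\in F_s(\lambda)$ if and only if $\max_{S\ni e}g_s(S)=\max_Sg_s(S)$, which is a closed condition on $s$. We may therefore define
\[
\theta_\lambda(e)=\max\{s\geq0\mid e\in F_s(\lambda)\},
\]
and then $F_s(\lambda)=\{e\mid\theta_\lambda(e)\geq s\}$. By \eqref{eq:nested}, $|\theta_\lambda(e)-\theta_\mu(e)|\leq\|\lambda-\mu\|_1$. When $s=\lambda(e)$, adding $e$ to a set never decreases $g_s$, so $\theta_\lambda(e)\geq\lambda(e)$. This proves (a).

Let $s_1>\dots>s_m\geq0$ be the values of $\theta_\lambda$. Put $G_0=\emptyset$ and $G_a=F_{s_a}(\lambda)$, so that $G_m=E$, and define
\[
\N_\lambda=\bigoplus_{a=1}^m\,(\N|G_a)/G_{a-1}.
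\]
This matroid is contained in $\N$ by \eqref{eq:chain}. It is loopless because every $G_{a-1}$ is a flat.

For $s$ slightly larger than $s_a$ we have $F_s(\lambda)=G_{a-1}$. By continuity in $s$, both $G_{a-1}$ and $G_a$ maximize $g_{s_a}$. Consequently
\begin{equation}\label{eq:density}
\lambda(A)\leq s_a\big(\rho(A\cup G_{a-1})-\rho(G_{a-1})\big)\qquad\text{for all }A\subseteq G_a\setminus G_{a-1},
\end{equation}
with equality for $A=G_a\setminus G_{a-1}$. Set $s_{m+1}=0$. For $x\in P(\N)$, the equality case yields
\[
\theta_\lambda\cdot x=\sum_{a=1}^m(s_a-s_{a+1})\,x(G_a)\leq\sum_{a=1}^m(s_a-s_{a+1})\,\rho(G_a)=\sum_{a=1}^ms_a\big(\rho(G_a)-\rho(G_{a-1})\big)=\lambda(E),
\]
which is (b).

Finally, let $I\in\N_\lambda$. The part of $\cl_{\N_\lambda}(I)$ in $G_a\setminus G_{a-1}$ has rank $|I\cap(G_a\setminus G_{a-1})|$ in the $a$th summand. Applying \eqref{eq:density} to these parts and summing over $a$ gives (c).
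\end{proof}

The second splitting comes from a vertex of the linear relaxation, as in \cite{LOSZ}. We allow different ground sets in order to cover Theorem \ref{thm:matchoid}.

\begin{lemma}\label{lem:blocks}
Let $\M_1,\dots,\M_n$ be matroids on sets $V_1,\dots,V_n$ with union $V$, and let $t_1,\dots,t_n>0$. Suppose that $x$ is a vertex of the polytope
\[
Q=\{y\in\R^V\mid y|_{V_i}\in t_iP(\M_i)\text{ for all }i\}
\]
and that all its coordinates are positive. Then each $V_i$ can be partitioned into nonempty blocks $B$, each carrying a loopless matroid $\N_{i,B}$, so that:
\begin{enumerate}
\item[(a)] $\bigoplus_B\N_{i,B}\subseteq\M_i$ for every $i$;
\item[(b)] $x|_B\in t_iP(\N_{i,B})$ for every block $B$ of $V_i$;
\item[(c)] if $z\in\R^V$ satisfies $z(B)=0$ for all blocks $B$ of all $n$ partitions, then $z=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $i$, write $\rho=\rho_{\M_i}$, and call $S\subseteq V_i$ \textit{tight} if $x(S)=t_i\rho(S)$. By submodularity, unions and intersections of tight sets are tight. Take a maximal chain $\emptyset=T_0\subsetneq\dots\subsetneq T_\ell$ of tight sets. If $T_\ell\neq V_i$, append $T_{\ell+1}=V_i$. The blocks are the differences $B=T_a\setminus T_{a-1}$, and $\N_{i,B}=(\M_i|T_a)/T_{a-1}$. Part (a) is then \eqref{eq:chain}.

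For every such block, $T_{a-1}$ is tight. Thus each $A\subseteq B$ satisfies
\[
x(A)=x(A\cup T_{a-1})-x(T_{a-1})\leq t_i\big(\rho(A\cup T_{a-1})-\rho(T_{a-1})\big).
\]
This gives (b) by Theorem \ref{thm:polytope}. Since $x$ is positive, it also shows that $\N_{i,B}$ is loopless.

Let $S$ be tight. By maximality of the chain, $S\subseteq T_\ell$, and for $1\leq a\leq\ell$ the tight set $(S\cap T_a)\cup T_{a-1}$ equals $T_{a-1}$ or $T_a$. Hence $S$ is a union of blocks. A vector $z$ as in (c) therefore sums to zero on every tight set of every $\M_i$. All other inequalities in the description of $Q$ given by Theorem \ref{thm:polytope} are strict at $x$, so $x\pm\varepsilon z\in Q$ for small $\varepsilon>0$. As $x$ is a vertex, $z=0$.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:matchoid}}

Both theorems will be deduced from Lemma \ref{lem:main}. In it, $X_j$ is the set of elements released from the $j$th matroid. An ordinary element $e$ is charged $\tau_j-x(e)$ by that matroid. A released element is charged only for the elements that precede it in the ground set $B_j$, whatever the rank of the matroid may be.

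\begin{lemma}\label{lem:main}
Let $V$ be a finite linearly ordered set, let $x\in\R^V_{\geq0}$, and let $\alpha>0$. For $1\leq j\leq m$, let $X_j\subseteq B_j\subseteq V$, let $\tau_j>0$, and let $\N_j$ be a loopless matroid on $B_j$ with $x|_{B_j}\in\tau_jP(\N_j)$. For $e\in B_j$, put
\[
c_j(e)=\begin{cases}
x(\{f\in B_j\mid f<e\})&\text{if }e\in X_j,\\
\tau_j-x(e)&\text{if }e\notin X_j.
\end{cases}
\]
Assume that
\begin{equation}\label{eq:charge}
x(e)+\sum_{j:\,e\in B_j}c_j(e)\leq\alpha\qquad\text{for every }e\in V.
\end{equation}
Then for every $w\in\R^V_{\geq0}$ there is a set $I\subseteq V$ such that $I\cap B_j\in\N_j$ for all $j$ and $w\cdot x\leq\alpha\,w(I)$.
\end{lemma}

\begin{proof}
We will find a vector $\lambda\geq0$ and a set $I$ with $w\cdot x\leq\alpha\lambda(V)$ and $\lambda(V)\leq w(I)$.

For $\lambda\in\R^V_{\geq0}$, let $\lambda_j\in\R^{B_j}_{\geq0}$ agree with $\lambda$ on $B_j\setminus X_j$ and vanish on $X_j$. Let $\theta_j$ and $\N_j'\subseteq\N_j$ be the vector and the matroid that Lemma \ref{lem:density} assigns to $\lambda_j$ for the matroid $\N_j$. Define the price of $f\in B_j$ in the $j$th matroid by
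\[
p_j(f)=\theta_j(f)-\lambda_j(f)+\lambda(\{e\in X_j\mid e>f\}),
\]
and the total price of $f\in V$ by
\[
\pi_\lambda(f)=\lambda(f)+\sum_{j:\,f\in B_j}p_j(f).
\]
By Lemma \ref{lem:density}(a), $\pi_\lambda$ is continuous in $\lambda$ and $\pi_\lambda\geq\lambda$. Hence
\[
\lambda\mapsto\max(0,\ \lambda+w-\pi_\lambda),
\]
with the maximum taken in each coordinate, maps the box $\prod_{e\in V}[0,w(e)]$ continuously to itself. From now on, let $\lambda$ be a fixed point, which exists by Theorem \ref{thm:brouwer}. Then
\begin{equation}\label{eq:fixed}
w(e)\leq\pi_\lambda(e)\text{ for all }e,\qquad\text{with equality whenever }\lambda(e)>0.
\end{equation}

We first bound $w\cdot x$. Lemma \ref{lem:density}(b) gives $\theta_j\cdot x|_{B_j}\leq\tau_j\lambda(B_j\setminus X_j)$, and so
\begin{align*}
\sum_{f\in B_j}x(f)p_j(f)
&\leq\sum_{e\in B_j\setminus X_j}\lambda(e)\big(\tau_j-x(e)\big)+\sum_{e\in X_j}\lambda(e)\,x(\{f\in B_j\mid f<e\})\\
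&=\sum_{e\in B_j}\lambda(e)c_j(e).
\end{align*}
Summing over $j$ and using \eqref{eq:fixed} and \eqref{eq:charge}, we obtain
\begin{equation}\label{eq:upper}
w\cdot x\leq\pi_\lambda\cdot x\leq\sum_{e\in V}\lambda(e)\Big(x(e)+\sum_{j:\,e\in B_j}c_j(e)\Big)\leq\alpha\lambda(V).
\end{equation}

Next we construct $I$. Go through the elements $e$ with $\lambda(e)>0$ in increasing order. Say that $j$ \textit{blocks} $e$ if $e\in B_j$ and $e$ lies in the $\N_j'$-closure of the previously accepted elements of $B_j$. Accept $e$ if no index blocks it. Let $I$ be the set of accepted elements, and put $I_j=I\cap B_j$. Then $I_j\in\N_j'\subseteq\N_j$ for every $j$.

Let $D_j$ be the set of elements blocked by $j$, so that $D_j\subseteq\cl_{\N_j'}(I_j)\setminus I_j$. For its ordinary elements, Lemma \ref{lem:density}(c) gives
\[
\lambda(D_j\setminus X_j)=\lambda_j(D_j)\leq\theta_j(I_j)-\lambda_j(I_j).
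\]
For its released elements, we use only that $\N_j'$ is loopless. This implies that each element of $D_j$ is preceded by at least one element of $I_j$, and so
\[
\lambda(D_j\cap X_j)\leq\sum_{f\in I_j}\lambda(\{e\in X_j\mid e>f\}).
\]
Together, the last two inequalities give $\lambda(D_j)\leq p_j(I_j)$. Every element with $\lambda(e)>0$ is accepted or blocked. Therefore
\[
\lambda(V)\leq\lambda(I)+\sum_{j=1}^m\lambda(D_j)\leq\lambda(I)+\sum_{j=1}^mp_j(I_j)=\pi_\lambda(I)=w(I),
\]
where the last equality follows from \eqref{eq:fixed} because $\lambda$ is positive on $I$. Combined with \eqref{eq:upper}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $x$ is a vertex of $Q=\bigcap_it_iP(\M_i)$ at which $w\cdot x$ is largest, and that $x\neq0$. Restricting all the matroids to the support of $x$ replaces $Q$ by one of its faces, of which $x$ is still a vertex. So we may also assume that all coordinates of $x$ are positive.

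Lemma \ref{lem:blocks} now provides $k$ partitions of $V$. List all their blocks as $B_1,\dots,B_m$, where blocks of different partitions are listed separately even if they are equal as sets. Let $\N_j$ be the matroid on $B_j$, and put $\tau_j=t_i$ if $B_j$ belongs to the $i$th partition.

We claim that for every nonempty $S\subseteq V$ there is an index $j$ with
\begin{equation}\label{eq:small}
1\leq|B_j\cap S|\leq k-1.
\end{equation}
Otherwise, each partition has at most $|S|/k$ blocks that meet $S$. The system of equations $z(B_j\cap S)=0$ in the unknown $z\in\R^S$, with one equation for each block that meets $S$, then has at most $|S|$ equations. These equations are linearly dependent, because those from the first partition and those from the second both add up to $z(S)=0$. Hence the system has a nonzero solution. Extending it by zero contradicts Lemma \ref{lem:blocks}(c).

We now order $V$ from its last element to its first, and choose the sets $X_j$ along the way. Begin with $S=V$ and with every $X_j$ empty. While $S\neq\emptyset$, choose $j$ satisfying \eqref{eq:small}, and choose $e\in B_j\cap S$ with $x(e)$ largest. Declare $e$ to come after all other elements of $S$, add it to $X_j$, and remove it from $S$.

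Consider any $e\in V$. It lies in exactly one set $X_j$, and we let $h$ be the index of the partition to which $B_j$ belongs. At most $k-2$ elements of $B_j$ precede $e$, and the value of $x$ at each of them is at most $x(e)$. Thus, in the notation of Lemma \ref{lem:main}, $c_j(e)\leq(k-2)x(e)$. For each $i\neq h$, the block of the $i$th partition that contains $e$ charges it $t_i-x(e)$. The left-hand side of \eqref{eq:charge} is therefore at most
\[
x(e)+(k-2)x(e)+\sum_{i\neq h}\big(t_i-x(e)\big)=\sum_{i\neq h}t_i\leq t_2+\dots+t_k.
\]
By Lemma \ref{lem:blocks}(b), we may apply Lemma \ref{lem:main} with $\alpha=t_2+\dots+t_k$. By Lemma \ref{lem:blocks}(a), the resulting set $I$ is independent in every $\M_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:matchoid}]
As before, we may assume that $x$ is a vertex with positive coordinates of the polytope in Lemma \ref{lem:blocks}, now with all $t_i=1$. List the blocks as $B_1,\dots,B_m$, and put $\tau_j=1$. By Lemma \ref{lem:blocks}(c), every nonempty $S\subseteq V$ meets at least $|S|$ blocks. Each element lies in at most $k$ blocks, so some $j$ satisfies $1\leq|B_j\cap S|\leq k$.

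Order $V$ by the procedure in the previous proof, using such an index $j$ at each step. This time, add the chosen element $e$ to $X_j$ only if $x(e)<1/k$. Note that $x(e)\leq1$ for every $e$. If $x(e)<1/k$, the left-hand side of \eqref{eq:charge} is at most
\[
x(e)+(k-1)x(e)+(k-1)\big(1-x(e)\big)=k-1+x(e).
\]
If $x(e)\geq1/k$, it is at most
\[
x(e)+k\big(1-x(e)\big)=k-(k-1)x(e).
\]
In both cases it is at most $k-1+1/k$. Lemma \ref{lem:main} and Lemma \ref{lem:blocks}(a) give the required set.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB}
R. Aharoni and E. Berger, \textit{The intersection of a matroid and a simplicial complex}, Trans. Amer. Math. Soc. \textbf{358} (2006), 4895--4917.

\bibitem{ABGK}
R. Aharoni, E. Berger, H. Guo, and D. Kotlar, \textit{Coloring, list coloring, and fractional coloring in intersections of matroids}, Combinatorica \textbf{45} (2025), Article 46.

\bibitem{ABJKZ}
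R. Aharoni, E. Berger, A. Jo\'o, D. Kotlar, and R. Ziv, \textit{The chromatic number of the intersection of matroids}, arXiv:2612.35205 (2026).

\bibitem{BM}
E. Berger and D. McGinnis, \textit{A common generalization to strengthenings of Drisko's theorem for intersections of two matroids}, arXiv preprint (November 2025).

\bibitem{ChanLau}
Y. H. Chan and L. C. Lau, \textit{On linear and semidefinite programming relaxations for hypergraph matching}, Math. Program. \textbf{135} (2012), 123--148.

\bibitem{CCFPW}
J. Correa, A. Cristi, A. Fielbaum, T. Pollner, and S. M. Weinberg, \textit{Optimal item pricing in online combinatorial auctions}, Proc. IPCO 2022.

\bibitem{Edmonds}
J. Edmonds, \textit{Submodular functions, matroids, and certain polyhedra}, in Combinatorial Structures and their Applications, Gordon and Breach, 1970, 69--87.

\bibitem{Fujishige}
S. Fujishige, \textit{Lexicographically optimal base of a polymatroid with respect to a weight vector}, Math. Oper. Res. \textbf{5} (1980), 186--196.

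\bibitem{Furedi}
Z. F\"uredi, \textit{Maximum degree and fractional matchings in uniform hypergraphs}, Combinatorica \textbf{1} (1981), 155--162.

\bibitem{FKS}
Z. F\"uredi, J. Kahn, and P. D. Seymour, \textit{On the fractional matching polytope of a hypergraph}, Combinatorica \textbf{13} (1993), 167--180.

\bibitem{KW}
R. Kleinberg and S. M. Weinberg, \textit{Matroid prophet inequalities}, Proc. STOC 2012.

\bibitem{LSV}
J. Lee, M. Sviridenko, and J. Vondr\'ak, \textit{Matroid matching: the power of local search}, SIAM J. Comput. \textbf{42} (2013), 357--379.

\bibitem{LOSZ}
A. Linhares, N. Olver, C. Swamy, and R. Zenklusen, \textit{Approximate multi-matroid intersection via iterative refinement}, Math. Program. \textbf{183} (2020), 397--418.

\bibitem{Oxley}
J. Oxley, \textit{Matroid theory}, 2nd ed., Oxford University Press, 2011.

\bibitem{Soto}
J. A. Soto, \textit{Matroid secretary problem in the random-assignment model}, SIAM J. Comput. \textbf{42} (2013), 178--211.

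\end{thebibliography}

\end{document}
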